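\documentclass[10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\osc}{osc}

\title[Harmonic Measure Rigidity]{Harmonic Measure Rigidity in Pinched Negative Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The ideal boundary of the universal cover of a closed negatively curved manifold carries three natural measure classes: harmonic, visibility and Patterson--Sullivan. Sullivan conjectured that the first two agree only for locally symmetric metrics, and the same is conjectured for the first and the third. We prove both conjectures, in every dimension $n\geq3$, when the curvature is pinched by a constant depending only on $n$. We need no bound on the volume or on the derivatives of the curvature, and the manifold is not assumed to carry a hyperbolic metric.
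\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected smooth Riemannian manifold of negative curvature, with universal cover $X$, and fix $o\in X$. There are three classical ways to choose a random point of the ideal boundary $\partial X$. The \emph{harmonic measure} $\omega$ is the law of the limit of Brownian motion started at $o$. The \emph{visibility measure} is the law of the endpoint of a geodesic ray leaving $o$ in a uniformly chosen direction. The \emph{Patterson--Sullivan measure} describes how an orbit of $\Gamma=\pi_1(M)$ accumulates at infinity, and corresponds to the measure of maximal entropy of the geodesic flow.

The classes of these measures do not depend on $o$. Each is ergodic under $\Gamma$, so any two are either equivalent or mutually singular. All three agree when $M$ is locally symmetric. Katok's entropy conjecture is the converse for the last two. We consider the converse for the pairs involving harmonic measure.

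\begin{quest}\label{q}
Suppose that the harmonic measure is equivalent to the visibility measure, or to the Patterson--Sullivan measure. Must $M$ be locally symmetric?
\end{quest}

A positive answer in the first case is known as Sullivan's conjecture \cite{Sul83}. The second case goes back to Kaimanovich and Ledrappier \cite{Kai90,Led90}. We answer both under a pinching condition. We say that $M$ is \emph{$\eps$-pinched} if, after rescaling, its sectional curvatures lie in $[-(1+\eps)^2,-1]$.

\begin{thm}\label{thm:PS}
For every $n\geq3$ there is $\eps_n>0$ with the following property. If $M$ is a closed $\eps_n$-pinched $n$-manifold whose harmonic and Patterson--Sullivan measures are not mutually singular, then $M$ has constant curvature.
\end{thm}

\begin{thm}\label{thm:vis}
Let $n\geq 3$ and let $M$ be a closed $\eps_n$-pinched $n$-manifold. If its harmonic and visibility measures are not mutually singular, then $M$ has constant curvature.
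\end{thm}

The constant $\eps_n$ is the same for all manifolds of dimension $n$. In particular the theorems cover a $C^2$-neighborhood of every real hyperbolic metric. For $n\geq4$ they also cover the Gromov--Thurston manifolds \cite{GT87}, which have arbitrarily well pinched metrics but no metric of constant curvature.

Let $\beta$ be the entropy of Brownian motion on $X$, $\ell$ its linear drift, and $h$ the volume entropy. One always has $\beta\leq\ell h$, with equality exactly when the harmonic and Patterson--Sullivan classes agree \cite{Led90}. We therefore obtain:

\begin{cor}
Let $M$ be a closed $\eps_n$-pinched manifold of dimension $n\geq3$ and nonconstant curvature. Then $\beta<\ell h$, and the harmonic measure is singular with respect to both other measures. For $n\geq4$ this applies to every $\eps_n$-pinched metric on a Gromov--Thurston manifold.
\end{cor}

\begin{rmk}
We do not answer Question \ref{q} without pinching. The constant $\eps_n$ comes from a compactness argument and is not explicit. The other rank one symmetric spaces are outside our range.
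\end{rmk}

\subsection{Perspectives and related results}

For surfaces, Question \ref{q} was answered by Katok \cite{Kat88} and Ledrappier \cite{Led90} by means of uniformization. In higher dimensions, Ledrappier \cite{Led90} and Yue \cite{Yue95} showed that horospheres have constant mean curvature under stronger hypotheses, such as equality of the measures themselves at every base point. Local symmetry then follows from \cite{FL92,BFL92,BCG95}. See \cite{LS19} for a survey. To our knowledge, the literature contains no answer to Question \ref{q} for an open set of metrics in dimension $n\geq3$.

More is known about Katok's conjecture. Flaminio \cite{Fla95} treated deformations of real hyperbolic metrics, and Humbert \cite{Hum24} treated $C^N$-neighborhoods of real and complex hyperbolic metrics. A recent preprint \cite{OAI26} announces a proof in general. These results do not concern harmonic measure, and we do not use them.

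Each hypothesis in Question \ref{q} is an equality of marked spectra. It says that the decay rate of the Green function along every closed geodesic is given by its unstable Jacobian, or by $h$ times its length. Beaufort, Mu\~noz-Thon and Richardson \cite{BMR26}, following Guillarmou and Lefeuvre \cite{GL19}, exploit such an equality for the magnetic action. They expand the action, which is a critical value, by Taylor's formula. A stability estimate for the linear problem then bounds the unknown by a remainder of higher order, so the unknown vanishes.

Our argument resembles this scheme, though it uses none of its estimates. Our small parameter is a scale on $\partial X$ rather than the size of a perturbation, which is why no hyperbolic metric on $M$ is needed. The role of the stability estimate is played by a theory of harmonic polynomials at infinity (Lemma \ref{lem:poly}).

The new point is the comparison of two expansions in a pair of boundary points. The cross ratio of the Green function expands as a nondegenerate pairing of harmonic polynomials in the two variables. The cross ratio of length is a critical value, and so its expansion, to the order we need, has no term that is non-smooth in both variables. If the two agree, harmonic polynomials must be true polynomials. This forces the Anosov splitting to be smooth.

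Several tools are adapted from earlier work. Lemma \ref{lem:poly} follows the compactness method of Avellaneda and Lin \cite{AL89} and Simon's three-annulus argument \cite{Sim83}. The slope $S$ of Section \ref{sec:geod} is a template in the sense of Tsujii and Zhang \cite{TZ23}, and is related to the Anosov cocycle of Hurder and Katok \cite{HK90}. The last step of Section \ref{sec:PS} is a version of Hasselblatt's bootstrap \cite{Has92}.

\subsection*{Organization of this article}
Section \ref{sec:prelim} collects facts on harmonic functions and on the space of geodesics. In Section \ref{sec:lemmata} we establish the two expansions and compare them. Theorem \ref{thm:PS} is proved in Section \ref{sec:PS}, and Theorem \ref{thm:vis} in Section \ref{sec:vis}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $d=n-1\geq2$ and $\delta=1/8$. The manifold $X$ is complete and simply connected, with curvature in $[-a^2,-1]$, where $a=1+\eps\leq 1.1$. We write $\varphi_t$ for the geodesic flow, $\gamma_v$ for the geodesic of $v\in SX$, and $v^\pm\in\partial X$ for its endpoints.

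Sections \ref{sec:harm}--\ref{sec:model} and Lemmas \ref{lem:poly}--\ref{lem:nondeg} involve no group, and their constants depend only on $n$. These three lemmas determine $\eps_n$. Elsewhere $X$ covers the closed manifold $M$, and constants may depend on $M$.

\subsection{Harmonic functions at infinity}\label{sec:harm}

Let $G$ be the Green function of $X$. The Martin kernel and the Na\"im kernel are
\[
P_\eta(z)=\lim_{z'\to\eta}\frac{G(z,z')}{G(o,z')},\qquad
\Theta(\xi,\eta)=\lim_{z\to\xi}\frac{P_\eta(z)}{G(z,o)} .
\]
The function $P_\eta$ is the only positive harmonic function that equals $1$ at $o$ and tends to $0$ on $\partial X\setminus\{\eta\}$. The kernel $\Theta$ is symmetric, positive and continuous off the diagonal \cite{AS85,Anc87}. For $v\in SX$ with $(\xi_0,\eta_0)=(v^+,v^-)$, set
\begin{equation}\label{eq:N}
N_v(\xi,\eta)=\frac{\Theta(\xi,\eta)\,\Theta(\xi_0,\eta_0)}{\Theta(\xi,\eta_0)\,\Theta(\xi_0,\eta)} .
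\end{equation}

Let $D_t(v)$ be the half-space of points whose nearest point on $\gamma_v$ has parameter greater than $t$. We use the boundary Harnack principle in the following form.

\begin{lemma}[\cite{AS85,Anc87}]\label{lem:BHP}
There are $C,\alpha,T_0>0$, depending only on $n$, with the following property. If $u_1,u_2$ are positive harmonic functions on $D_0(v)$ that tend to $0$ at infinity, then for $t\geq T_0$
\[
\sup_{D_t(v)}u_1\leq Ce^{-\alpha t}u_1(\gamma_v(T_0)),\qquad
\osc_{D_t(v)}\log\frac{u_1}{u_2}\leq Ce^{-\alpha t}.
\]
\end{lemma}

We call $f$ \emph{$\eta$-harmonic} if $fP_\eta$ is harmonic, and we write $\|f\|_{v,t}=\sup_{D_t(v)}|f|$. Let $\eta=v^-$, and let $f$ be $\eta$-harmonic on $D_t(v)$ with $|f|\leq1$. Apply Lemma \ref{lem:BHP} to $(f+2)P_\eta$ and $P_\eta$ on smaller half-spaces, and use the gradient estimate in the interior. It follows that, for $t'>t$, the function $f$ extends continuously to the closure of $D_{t'}(v)$ in $X\cup\partial X$. Its modulus of continuity, in the closed ball model centered at $\gamma_v(t)$, depends only on $n$ and $t'-t$. We denote the extension by $f$ as well.

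\subsection{Hyperbolic space and limits}\label{sec:model}

Take the upper half-space $\Hy^n=\{(x,\varrho)\in\R^d\times\R_+\}$, and let $v$ be based at $(0,1)$ with $v^+=0$ and $v^-=\infty$. Then $D_t(v)$ is the Euclidean half-ball of radius $e^{-t}$, and $P_\infty=\varrho^d$. A function is $\infty$-harmonic when
\[
\Delta_xf+\partial_\varrho^2f+\frac{d+1}{\varrho}\,\partial_\varrho f=0.
\]
So bounded $\infty$-harmonic functions on $D_t(v)$ are the bounded $O(d+2)$-invariant harmonic functions on the ball of radius $e^{-t}$ in $\R^d\times\R^{d+2}$. The singularity along $\R^d$ is removable.

Restriction to $\R^d$ identifies the invariant harmonic polynomials of degree at most $k$ with all polynomials of degree at most $k$ on $\R^d$. We denote the dimension of this space by $d_k$.

For $\zeta\in\R^d\setminus\{0\}$ put $y=\zeta/|\zeta|^2$. The ratio $P_\zeta/P_\infty$, normalized to be $1$ at the origin, is the Newton kernel of $\R^{2d+2}$:
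\begin{equation}\label{eq:newton}
(1-2w\cdot y+|w|^2|y|^2)^{-d}=\sum_{m\geq0}Z_m(w,y),\qquad w\in\R^{2d+2},\quad |w||y|<1.
\end{equation}
Here $Z_m$ is a positive multiple of the reproducing kernel for homogeneous harmonic polynomials of degree $m$. Since $y\in\R^d$, only the invariant ones contribute. Hence
\begin{equation}\label{eq:Z}
Z_m(w,y)=\sum_if_i(w)f_i(y),
\end{equation}
where $(f_i)$ is a basis of the invariant homogeneous harmonic polynomials of degree $m$.

By a \emph{convergent sequence} $v_j\to v$ we mean one of two things. Either all the vectors lie in one space $SX$, or $v_j\in SX_j$ with $\eps_j\to0$ and $v\in S\Hy^n$. In the second case we identify $X_j\cup\partial X_j$ with $\Hy^n\cup\partial\Hy^n$ by exponential maps at base points, and we ask that $\gamma_{v_j}\to\gamma_v$ locally uniformly. By Rauch comparison, the metrics then converge locally uniformly and the closed half-spaces converge in the closed ball.

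\begin{lemma}\label{lem:limit}
Let $v_j\to v$ be a convergent sequence.
\begin{enumerate}
\item If $\zeta_j\to\zeta$, then $P_{\zeta_j}\to P_\zeta$ locally uniformly.
\item Let $f_j$ be uniformly bounded $v_j^-$-harmonic functions on $D_t(v_j)$. Then a subsequence converges to a $v^-$-harmonic function $f$, uniformly on the closure of $D_{t'}(v)$ for every $t'>t$. In particular $\|f_j\|_{v_j,t'}\to\|f\|_{v,t'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Locally bounded harmonic functions have locally bounded gradients. Their limits are harmonic, because the equations are in divergence form and their coefficients converge locally uniformly. By the first estimate of Lemma \ref{lem:BHP}, any limit of $P_{\zeta_j}$ tends to $0$ on the boundary away from $\zeta$. This gives (1). Part (2) follows from (1) and the uniform modulus of continuity above.
\end{proof}

\subsection{The space of geodesics}\label{sec:geod}

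Let $\cG$ be the symplectic manifold of oriented geodesics of $X$. The geodesics with a given forward endpoint $\xi$ form a Lagrangian submanifold $L_\xi$. Those with a given backward endpoint $\eta$ form a Lagrangian submanifold $L^\eta$. Unstable Jacobi fields grow at rates between $1$ and $a$. We need two standard consequences of this.

\emph{Affine structures.} Since $a<2$, the flow can be linearized along strong unstable leaves \cite{GK98,Sad05,KS06}. Identify the leaf of $v$ with $\partial X\setminus\{v^-\}$ by forward endpoints, and $E^u(v)$ with $v^\perp$. There is then a $\Gamma$-equivariant family of smooth diffeomorphisms
\[
x_v\colon\partial X\setminus\{v^-\}\to E^u(v),\qquad x_v(v^+)=0,\qquad x_{\varphi_tv}=d\varphi_t\circ x_v .
\]
The map $x_v$ is tangent to the identity at $v$, and depends continuously on $v$ in the $C^\infty$ topology. Moreover $x_w\circ x_v^{-1}$ is affine whenever $w^-=v^-$.

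Thus $\partial X\setminus\{\eta\}$ is an affine space. We write $V(\eta)$ for its space of translations and $\cP_k(\eta)$ for its polynomials of degree at most $k$. Given $v$, we use the coordinates $x=x_v(\xi)$ and $y=x_{-v}(\eta)$. There is $c_0>0$ such that
\begin{equation}\label{eq:balls}
|x|\leq c_0e^{-at}\ \Longrightarrow\ \xi\in\overline{D_t(v)}\qquad(t\geq0),
\end{equation}
and similarly for $y$. The symplectic form gives a nondegenerate pairing $\Omega_v(x,y)$ on $V(v^-)\times V(v^+)$, which depends only on the geodesic.

\emph{Regularity.} For every $j$, the $j$-jet of the strong stable leaf through $v$ is a $C^{3/2}$ function of $v$. For $j=1$ see \cite{Has94}. For $j\geq2$, suppose the $(j-1)$-jet is $C^{3/2}$. The $j$-jets extending it form a $C^{3/2}$ affine bundle modeled on $\operatorname{Hom}(\Sym^jE^s,TSM/E^s)$. The map $\varphi_{-t}$ contracts its fibers by $Ce^{-jt}$, while $\varphi_t$ is $Ce^{at}$-Lipschitz. Since $\frac32a<2$, the $C^r$ section theorem \cite{HPS77} applies. The same holds for unstable leaves. In particular $\partial X$ is a $C^1$ manifold with charts $x_v$.

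Fix $v$, with $(\xi_0,\eta_0)=(v^+,v^-)$, and take bases in which $\Omega_v(x,y)=x\cdot y$. There is a Darboux chart $(p,q)$ of $\cG$ near $\gamma_v$ in which
\[
L^{\eta_0}=\{q=0\},\qquad L_{\xi_0}=\{p=0\},
\]
with $p=x$ on the first axis and $q=y$ on the second. To get it, straighten the two transverse Lagrangians, and then apply the cotangent lift of a diffeomorphism of each axis in turn. The second diffeomorphism is tangent to the identity, so its lift fixes the first axis. The size of these charts and their $C^l$ bounds are uniform in $v$.

In this chart
\[
L_\xi=\{p=\partial_q\sigma(x,q)\},\qquad L^\eta=\{q=\partial_p\sigma'(p,y)\},
\]
with $\sigma(x,0)=\sigma'(0,y)=0$. The axes are leaves, so $\sigma(0,q)=\sigma'(p,0)=0$. By the regularity of the jets,
\begin{equation}\label{eq:sigma}
\sigma(x,q)=x\cdot q+\tfrac12S(x)(q,q)+S_3(x)(q,q,q)+O(|x||q|^4).
\end{equation}
Here $S$ and $S_3$ are uniformly $C^{3/2}$ and vanish at $0$. The expansion may be differentiated twice in $q$, or once in each of $x$ and $q$. The matrix $S(x)$ is the slope of the stable direction at $(x,0)$. We define $S'(y)$ and $S_3'(y)$ from $\sigma'$ in the same way.

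Let $(\cdot|\cdot)$ be the Gromov product at $o$, and put
\[
\Phi_v(\xi,\eta)=2\big[(\xi|\eta)+(\xi_0|\eta_0)-(\xi|\eta_0)-(\xi_0|\eta)\big].
\]
With the appropriate sign for the symplectic form, $\Phi_v$ is the symplectic area of the quadrilateral bounded by $L^{\eta_0},L_\xi,L^\eta,L_{\xi_0}$; see \cite{Ota92}. Integrating $p\,dq$ around it gives
\begin{equation}\label{eq:crit}
\Phi_v(\xi,\eta)=\sigma(x,q)+\sigma'(p,y)-p\cdot q,\qquad (p,q)=L_\xi\cap L^\eta.
\end{equation}
The point $(p,q)$ is the critical point of the right-hand side.

Finally, let $J(x,y)>0$ be the Jacobian of the $C^1$ map $(x,y)\mapsto L_\xi\cap L^\eta$. This is the density of the Liouville measure of $\cG$. Put
\[
\Psi_v(\xi,\eta)=\log\frac{J(x,y)J(0,0)}{J(x,0)J(0,y)} .
\]

\begin{lemma}\label{lem:cross}
If $\omega$ is equivalent to the Patterson--Sullivan measure $\mu$, then $N_v=e^{h\Phi_v}$ for all $v$. If $\omega$ is equivalent to the visibility measure, then $N_v=e^{\Psi_v}$ near $(v^+,v^-)$ for all $v$.
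\end{lemma}

\begin{proof}
The measure $\Theta\,\omega\otimes\omega$ on $\cG$ is $\Gamma$-invariant \cite{Kai90}. The Bowen--Margulis current $e^{2h(\xi|\eta)}\mu\otimes\mu$ and the Liouville measure are invariant and ergodic. Under either hypothesis, $\Theta\,\omega\otimes\omega$ is equivalent to one of these two, hence proportional to it. So $\Theta$ agrees almost everywhere with $e^{2h(\xi|\eta)}$, respectively with $J$, up to a function of $\xi$ times a function of $\eta$. These factors cancel in \eqref{eq:N}. All the measures have full support, and we conclude by continuity.
\end{proof}

\section{Lemmata}\label{sec:lemmata}

We begin with the harmonic side. For $k\in\{0,1,2\}$ and $\eta=v^-$, let $\cH_k(\eta)$ be the space of $\eta$-harmonic functions $f$ on $X$ with
\[
\|f\|_{v,-t}=O(e^{(k+1/2)t})\qquad\text{as }t\to+\infty.
\]
This space depends only on $\eta$. Indeed, if $w^-=v^-$ then $D_{-t}(w)\subset D_{-t-C}(v)$ for some $C$ and all large $t$. In $\Hy^n$, the space $\cH_k(\infty)$ consists of the invariant harmonic polynomials of degree at most $k$.

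\begin{lemma}[Harmonic polynomials]\label{lem:poly}
If $\eps$ is small enough, the following hold for $k\leq2$, $\eta=v^-$ and $t\leq t'$.
\begin{enumerate}[(i)]
\item The space $\cH_k(\eta)$ has dimension $d_k$, and its elements are determined by their values on $\partial X\setminus\{\eta\}$.
\item Every $f\in\cH_k(\eta)$ satisfies $\|f\|_{v,t}\leq Ce^{(k+\delta)(t'-t)}\|f\|_{v,t'}$.
\item For every bounded $\eta$-harmonic $f$ on $D_t(v)$ there is $\tau f\in\cH_k(\eta)$ with $\|\tau f\|_{v,t}\leq C\|f\|_{v,t}$ and
\[
\|f-\tau f\|_{v,t'}\leq Ce^{-(k+1-\delta)(t'-t)}\|f\|_{v,t}.
\]
No other element of $\cH_k(\eta)$ approximates $f$ at this rate as $t'\to\infty$. In particular $\tau$ is linear and independent of $t$.
\item Along a subsequence of any convergent sequence $v_j\to v$, suitable bases of $\cH_k(v_j^-)$ converge to a basis of $\cH_k(v^-)$, uniformly on every half-space $D_t(v)$.
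\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1: the model.} Let $f$ be an invariant harmonic function on a ball of $\R^{2d+2}$, and let $m(\rho)$ be the supremum of $|f|$ on the ball of radius $\rho$. Fix a set $E\subset\R^d$ of $d_k$ points of norm less than $1/2$ on which no nonzero polynomial of degree at most $k$ vanishes. Let $s\in\{k+\delta,k+1-\delta\}$. For $T$ large, depending only on $n$:
\begin{enumerate}[(a)]
\item if $m(e^T)\leq e^{sT}$ and $m(e^{-T})\leq e^{-sT}$, then $m(1)<1$;
\item if $f$ is a polynomial of degree at most $k$, then $m(1)\leq\frac12e^{(k+\delta)T}m(e^{-T})$;
\item if $f$ vanishes on $e^{-T}E$, then $m(e^{-T})\leq\frac12e^{-(k+1-\delta)T}m(1)$.
\end{enumerate}
For (a), the homogeneous part of degree $i$ is bounded on the unit ball by $C^{i+1}e^{-|i-s|T}$, and $|i-s|\geq\delta$. For (b), we have $m(1)\leq Ce^{kT}m(e^{-T})$. For (c), the function $f$ differs from its Taylor polynomial of degree $k$ by at most $Ce^{-(k+1)T}m(1)$ on the ball of radius $e^{-T}$. That polynomial obeys the same bound on $e^{-T}E$, and hence on this ball.

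\emph{Step 2: transfer to $X$.} We drop $v$ from the norms. Call a bounded $\eta$-harmonic function on $D_t(v)$ \emph{$s$-slow at $t$} if $\|f\|_{t+T}\geq e^{-sT}\|f\|_t$. For $\eps$ small, and all $v$ and $t$, we claim:
\begin{enumerate}[(A)]
\item if $f$ is $s$-slow at $t$, then it is $s$-slow at $t+T$;
\item there are $d_k$ points of $\partial X\cap\overline{D_{t+T}(v)}$ such that no nonzero $f$ vanishing at them is $(k+1-\delta)$-slow at $t$;
\item there is a $d_k$-dimensional space of functions, all $(k+\delta)$-slow at $t$.
\end{enumerate}
We may take $t=0$. Suppose that one of these fails along a sequence with $\eps_j\to0$, and apply Lemma \ref{lem:limit} with base points $\gamma_{v_j}(0)$.

For (A), normalize a counterexample by $\|f\|_T=1$. After rescaling, its limit contradicts (a). For (B), take the points corresponding to $e^{-T}E$ and normalize by $\|f\|_0=1$. The limit contradicts (c).

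For (C), by \eqref{eq:Z} the derivatives of \eqref{eq:newton} in $y$ at $y=0$, of order at most $k$, span the invariant harmonic polynomials of degree at most $k$. Replace the derivatives by difference quotients. This gives $d_k$ finite combinations of ratios $P_\zeta/P_\infty$, with $|\zeta|\geq 2$, as close as we wish to a basis of these polynomials on the unit ball. The same combinations of Martin kernels of $X_j$ converge to them uniformly on $D_0$, by Lemmas \ref{lem:BHP} and \ref{lem:limit}. By (b), their span satisfies (C) for large $j$.

\emph{Step 3: proof of (i), (ii) and (iv).} Suppose that $f\in\cH_k(\eta)$ is not $(k+1-\delta)$-slow at some $t$. By (A), it is not $(k+1-\delta)$-slow at any $t-iT$ with $i\geq0$, which contradicts its growth. So the elements of $\cH_k(\eta)$ are $(k+1-\delta)$-slow everywhere. By (B), they are determined by their values at $d_k$ boundary points.

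It also follows that, when $\eps_j\to0$, elements with $\|f\|_0=1$ subconverge to a nonzero entire function of growth order less than $k+1$. This limit is a polynomial of degree at most $k$. By (b), for $\eps$ small all elements of $\cH_k(\eta)$ are therefore $(k+\delta)$-slow everywhere. This gives (ii).

Now take the space given by (C) at time $-iT$. By (A), its elements satisfy $\|f\|_{-lT}\leq e^{(k+\delta)lT}\|f\|_0$ for $0\leq l\leq i$. Choose an Auerbach basis for $\|\cdot\|_0$, that is, unit vectors $f_b$ with $\|\sum c_bf_b\|_0\geq\max|c_b|$. Let $i\to\infty$. By Lemma \ref{lem:limit} we obtain $d_k$ independent elements of $\cH_k(\eta)$, which proves (i). The same argument with Auerbach bases and (ii) proves (iv).

\emph{Step 4: proof of (iii).} We may assume that $t=0$ and $f\notin\cH_k(\eta)$. The space $\cH_k(\eta)+\R f$ has dimension $d_k+1$. So for each $i$ it contains some $g_i$ with $\|g_i\|_0=1$ that vanishes at the points given by (B) at time $iT$. By (B) and (A), $g_i$ is not $(k+1-\delta)$-slow at any of the times $0,T,\dots,iT$.

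A limit $g$ of the $g_i$ satisfies $\|g\|_0=1$ and $\|g\|_{lT}\leq e^{-(k+1-\delta)lT}$ for all $l\geq0$. By (ii), $g\notin\cH_k(\eta)$. So a multiple of $g$ has the form $f-\tau f$ with $\tau f\in\cH_k(\eta)$. Then
\[
e^{-(k+\delta)T}\|\tau f\|_0\leq\|\tau f\|_T\leq2\|f\|_0+e^{-(k+1-\delta)T}\|\tau f\|_0 .
\]
Hence $\|\tau f\|_0\leq C\|f\|_0$, and the estimate on $f-\tau f$ follows. Uniqueness follows from (ii).
\end{proof}

By (i), $\cH_0(\eta)$ consists of the constants, and we may regard $\cH_k(\eta)$ as a space of functions on $\partial X\setminus\{\eta\}$.

\begin{lemma}[Expansion of the Na\"im kernel]\label{lem:kernel}
For $k\leq2$ and $v\in SX$ there is $K_v^k\in\cH_k(v^-)\otimes\cH_k(v^+)$, depending only on the oriented geodesic $\gamma_v$, such that
\begin{equation}\label{eq:kernel}
|N_v(\xi,\eta)-K_v^k(\xi,\eta)|\leq Ce^{-(k+1-\delta)(t+t')}
\end{equation}
for all boundary points $\xi\in\overline{D_t(v)}$ and $\eta\in\overline{D_{t'}(-v)}$ with $t+t'\geq2T_0$. Along convergent sequences, $K^k_{v_j}\to K_v^k$. In $\Hy^n$, $K_v^k$ is the sum of the terms $m\leq k$ of \eqref{eq:newton}.
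\end{lemma}

\begin{proof}
Let $(\xi_0,\eta_0)=(v^+,v^-)$ and
\[
F(z,z')=\frac{\Theta(\xi_0,\eta_0)\,G(z,z')}{P_{\eta_0}(z)P_{\xi_0}(z')}.
\]
Off the diagonal, $F$ is $\eta_0$-harmonic in $z$ and $\xi_0$-harmonic in $z'$. Its boundary values are $N_v$, and $F(\xi_0,z')=1$.

If $z'\in D_{t'}(-v)$, then $G(\cdot,z')$ is harmonic on $D_{-t'}(v)$. Lemma \ref{lem:BHP} thus gives $\|F(\cdot,z')\|_{v,T_0-t'}\leq C$. Define
\[
K^k_v(\cdot,z')=\tau F(\cdot,z')=\sum_bf_b\,c_b(z'),
\]
where $(f_b)$ is a basis of $\cH_k(\eta_0)$. Lemma \ref{lem:poly}(iii) gives the bound \eqref{eq:kernel} for $F-K_v^k$ on $D_t(v)\times D_{t'}(-v)$.

Since $\tau$ is linear and bounded, it commutes with averaging in $z'$ against the harmonic measure of a small sphere. So each $c_b$ is $\xi_0$-harmonic on $X$. By (iii) and (ii), $|c_b|\leq Ce^{(k+\delta)t}$ on $D_{-t}(-v)$ for $t\geq0$. Hence $c_b\in\cH_k(\xi_0)$.

Along a convergent sequence, the $K^k_{v_j}$ are uniformly bounded on $D_0(v_j)\times D_0(-v_j)$, so they subconverge by (iv). For $\eta\in\partial X$, the function $F(\cdot,\eta)$ is the ratio $P_\eta/P_{\eta_0}$ normalized at $\xi_0$, and it converges by Lemma \ref{lem:limit}. The uniqueness in (iii) then identifies the limit with $K_v^k$. It also gives the formula in $\Hy^n$.
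\end{proof}

We write $K^k_{\xi,\eta}$ for $K_v^k$ when $(v^+,v^-)=(\xi,\eta)$. The next lemma uses all pairs of boundary points at once.

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
If $\eps$ is small enough, the following holds for $k\in\{1,2\}$. For every $\eta\in\partial X$, let $\lambda_\eta,\lambda'_\eta$ be nonzero linear forms on $\cH_k(\eta)$ that vanish on $\cH_{k-1}(\eta)$. If $k=2$, assume that $\lambda'_\eta=\lambda_\eta$. Then
\[
(\lambda_\eta\otimes\lambda'_\xi)K^k_{\xi,\eta}\neq0\qquad\text{for some }\xi\neq\eta .
\]
\end{lemma}

\begin{proof}
Suppose that there are counterexamples with $\eps_j\to0$. Normalize the forms, and apply Lemmas \ref{lem:poly}(iv) and \ref{lem:kernel} with a diagonal argument. We get nonzero forms $\lambda_\eta,\lambda_\eta'$ in $\Hy^n$, for $\eta\in\mathbb Q^d$, such that the pairing vanishes for all distinct $\xi,\eta\in\mathbb Q^d$.

In $\Hy^n$, the space $\cH_k(\eta)$ consists of the polynomials of degree at most $k$ in $\iota_\eta(\zeta)=(\zeta-\eta)/|\zeta-\eta|^2$. Our forms only see the part of degree $k$. After rescaling, they are given by unit tensors $w_\eta,w'_\eta\in\Sym^k\R^d$.

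Fix $\xi\neq\eta$, and let $I_e$ be the reflection in the hyperplane orthogonal to $e=\xi-\eta$. Put $x=\iota_\eta-\iota_\eta(\xi)$ and $y=\iota_\xi-\iota_\xi(\eta)$. The M\"obius maps $x/|x|^2$ and $|e|^2I_ey$ both send $\xi$ to $\infty$ and $\eta$ to $0$, and have the same derivative at $\eta$. So they are equal, and
\[
K^k_{\xi,\eta}=\sum_{m\leq k}Z_m(x,|e|^2I_ey).
\]
By \eqref{eq:Z}, $Z_k$ defines a positive definite inner product $Z$ on $\Sym^k\R^d$. The vanishing of the pairing reads
\[
Z(w_\eta,I_{\xi-\eta}w'_\xi)=0\qquad\text{for all distinct }\xi,\eta\in\mathbb Q^d.
\]

Partition the compact set of pairs of unit tensors into finitely many pieces of diameter at most $1/i$. For some piece, the set of $\eta$ with $(w_\eta,w'_\eta)$ in that piece is dense in some ball. The directions joining two points of this set are dense in the sphere. Letting $i\to\infty$, we find unit tensors $w,w'$, equal if $k=2$, with $Z(w,I_ew')=0$ for all $e\neq0$.

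If $k=1$, some reflection sends $w'$ to $w$, because $d\geq2$. If $k=2$, then $I_ew=w$ when $e$ is an eigenvector of $w$. In both cases $Z(w,w)=0$, which is absurd.
\end{proof}

From now on $\eps\leq\eps_n$, where $\eps_n\leq1/10$ is chosen so that the last three lemmas hold. We turn to the dynamical side. Call a function of $(x,y)$ \emph{$k$-split} if it is a finite sum of products $f(x)g(y)$ of continuous functions, where in each product $f$ or $g$ is a polynomial of degree at most $k$.

\begin{lemma}[Taylor expansion]\label{lem:taylor}
For $|x|,|y|\leq r$ with $r$ small, and uniformly in $v$,
\begin{equation}\label{eq:Phi}
\Phi_v=x\cdot y+\tfrac12S(x)(y,y)+\tfrac12S'(y)(x,x)+R(x,y)+O(r^{9/2}),
\end{equation}
where $R$ is a polynomial whose monomials have bidegree $(1,3)$, $(2,2)$ or $(3,1)$. Moreover:
\begin{enumerate}
\item for $c\in\R$ and $k\in\{1,2\}$, $e^{c\Phi_v}$ is a $k$-split function plus $O(r^{2k+1/2})$;
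\item $e^{\Psi_v}$ is a $1$-split function plus $O(r^{5/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\tilde\sigma=\sigma-x\cdot q$ and $\tilde\sigma'=\sigma'-p\cdot y$. By \eqref{eq:sigma}, the point $L_\xi\cap L^\eta$ is $(x+\hat p,\,y+\hat q)$, where
\begin{equation}\label{eq:pq}
\hat p=S(x)y+O(r^3),\qquad \hat q=S'(y)x+O(r^3).
\end{equation}
Both are $O(r^2)$. In \eqref{eq:crit} the terms linear in $\hat p$ and $\hat q$ coming from $x\cdot q+p\cdot y-p\cdot q$ cancel, so
\begin{align*}
\Phi_v&=x\cdot y-\hat p\cdot\hat q+\tilde\sigma(x,y+\hat q)+\tilde\sigma'(x+\hat p,y)\\
&=x\cdot y+\tilde\sigma(x,y)+\tilde\sigma'(x,y)+S(x)y\cdot S'(y)x+O(r^5).
\end{align*}
Replace $S_3$ and $S_3'$ by their linear parts, and do the same for $S$ and $S'$ in the last product. These functions are $C^{3/2}$ and vanish at $0$, so the error is $O(r^{9/2})$. This proves \eqref{eq:Phi}.

In particular $\Phi_v=x\cdot y+O(r^3)$, which gives (1) for $k=1$. For $k=2$ we use
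\begin{equation}\label{eq:exp}
e^{c\Phi_v}=1+c\Phi_v+\tfrac12c^2(x\cdot y)^2+O(r^5)
\end{equation}
and note that every term of \eqref{eq:Phi} other than the remainder is $2$-split.

For (2), differentiating the equations of $L_\xi$ and $L^\eta$ gives
\[
J(x,y)=\frac{\det\partial_x\partial_q\sigma(x,q)\;\det\partial_y\partial_p\sigma'(p,y)}{\det\big(I-\partial_q^2\sigma(x,q)\,\partial_p^2\sigma'(p,y)\big)} .
\]
By \eqref{eq:sigma}, $\log\det\partial_x\partial_q\sigma=u(x)\cdot q+Q_x(q)+O(r^3)$. Here the vector $u(x)$ and the quadratic form $Q_x$ are $C^{1/2}$ in $x$. By \eqref{eq:pq}, this equals $u(x)\cdot y$ plus a quadratic form in $(x,y)$, up to $O(r^{5/2})$. The second factor is treated in the same way, with a vector $u'(y)$.

The logarithm of the denominator is $-\tr(S(x)S'(y))+O(r^3)$, which is bilinear up to $O(r^{5/2})$. Therefore
\[
\Psi_v=(u(x)-u(0))\cdot y+x\cdot(u'(y)-u'(0))+b(x,y)+O(r^{5/2}),
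\]
with $b$ bilinear. Since $\Psi_v=O(r^{3/2})$, we have $e^{\Psi_v}=1+\Psi_v+O(r^3)$.
\end{proof}

We now compare the two sides. Lemma \ref{lem:poly}(ii) costs a factor $r^{-2(k+\delta)}$, and the remainder in Lemma \ref{lem:taylor} gains $r^{2k+1/2}$.

\begin{lemma}[Comparison]\label{lem:compare}
Let $k\in\{1,2\}$. Assume that $\cH_{k-1}(\eta)=\cP_{k-1}(\eta)$ for all $\eta$. Assume also that, for every $v$, the function $N_v$ is a $k$-split function plus $O(r^{2k+1/2})$ on $\{|x|,|y|\leq r\}$. Then $\cH_k(\eta)=\cP_k(\eta)$ for all $\eta$.
\end{lemma}

\begin{proof}
Let $\cV(\eta)$ be the image of $\cH_k(\eta)$ in $C^0(\partial X\setminus\{\eta\})/\cP_k(\eta)$. We first show that the image $[K^k_v]$ of $K_v^k$ in $\cV(v^-)\otimes\cV(v^+)$ is zero.

Suppose first that $v$ projects to a periodic vector, so that $d\gamma(v)=\varphi_Lv$ for some $\gamma\in\Gamma$ and $L>0$. The isometry $\gamma$ preserves $\cH_k(v^-)$. It acts linearly in the coordinate $x$, with norm at most $e^{-L}$. Let $B=\{|x|\leq c_0\}$, and for $f\in\cV(v^-)$ put
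\[
|f|_m=\inf_{g\in\cP_k(v^-)}\ \sup_{\gamma^mB}|f-g|,\qquad\text{so that}\quad|f|_m=|f\circ\gamma^m|_0 .
\]

The null space of $|\cdot|_0$ is invariant under $f\mapsto f\circ\gamma$, since $\gamma B\subset B$. As $\cV(v^-)$ has finite dimension, this null space is also invariant under the inverse map. Its elements are then polynomial on every $\gamma^{-m}B$, so they are zero. Thus $|\cdot|_0$ is a norm.

By Lemma \ref{lem:poly}(ii), the map $f\mapsto f\circ\gamma^{-m}$ has norm at most $Ce^{(k+\delta)mL}$ on $\cH_k(v^-)$. The same holds on the quotient $\cV(v^-)$, with a constant depending on $v$. Hence
\[
|f|_0\leq Ce^{(k+\delta)mL}|f|_m .
\]
By the Hahn--Banach theorem, any linear form $\lambda$ on $\cV(v^-)$ is represented by a signed measure $\mu_m$ on $\gamma^mB$ that annihilates $\cP_k(v^-)$ and has mass $O(e^{(k+\delta)mL})$. In the same way, a form $\lambda'$ on $\cV(v^+)$ is represented by a measure $\mu'_m$ on $\gamma^{-m}\{|y|\leq c_0\}$.

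The measure $\mu_m\otimes\mu_m'$ annihilates $k$-split functions. Its support lies in $\{|x|,|y|\leq c_0e^{-mL}\}$. By \eqref{eq:balls} and equivariance, it also lies in the closure of $D_{mL}(v)\times D_{mL}(-v)$. So \eqref{eq:kernel} and the hypothesis give
\[
|(\lambda\otimes\lambda')[K_v^k]|\leq Ce^{2(k+\delta)mL}\big(e^{-2(k+1-\delta)mL}+e^{-(2k+1/2)mL}\big).
\]
The right-hand side tends to $0$, because $2\delta<1/2$. So $[K_v^k]=0$.

The condition $[K^k_v]=0$ says that $K_v^k$ is killed by every finite difference of order $k+1$ in $x$ followed by one of order $k+1$ in $y$. By Lemma \ref{lem:kernel} and the continuity of $x_v$, this condition is closed in $v$. Periodic vectors are dense, so it holds for all $v$.

Suppose that $\cV(\eta)\neq0$ for every $\eta$, and pick a nonzero form $\lambda_\eta$ on each $\cV(\eta)$. Viewed on $\cH_k(\eta)$, it vanishes on $\cH_{k-1}(\eta)=\cP_{k-1}(\eta)$. Also $(\lambda_\eta\otimes\lambda_\xi)K^k_{\xi,\eta}=0$ for all $\xi\neq\eta$. This contradicts Lemma \ref{lem:nondeg}.

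Hence $\cH_k(\eta)\subset\cP_k(\eta)$ for some $\eta$, and the two spaces are equal since both have dimension $d_k$. The set of such $\eta$ is $\Gamma$-invariant, and it is closed by Lemma \ref{lem:poly}(iv). Since $\Gamma$ acts minimally on $\partial X$, it is all of $\partial X$.
\end{proof}

\section{Proof of Theorem \ref{thm:PS}}\label{sec:PS}

By Lemma \ref{lem:cross}, it is enough to show that $M$ has constant curvature whenever
\begin{equation}\label{eq:hyp}
\text{there is }c\neq0\text{ such that }N_v=e^{c\Phi_v}\text{ for all }v .
\end{equation}
We will use this statement again in the next section.

Assume \eqref{eq:hyp}. By Lemma \ref{lem:taylor}(1), we can apply Lemma \ref{lem:compare} with $k=1$ and then with $k=2$. Thus $K^2_v$ is a polynomial of degree at most $2$ in each of $x$ and $y$. Since $2(3-\delta)/a\geq5$, \eqref{eq:balls} and \eqref{eq:kernel} give
\[
e^{c\Phi_v}=K_v^2+O(r^5)\qquad\text{for }|x|,|y|\leq r.
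\]

Insert \eqref{eq:exp} and \eqref{eq:Phi}, and take the even part in $y$. This removes the terms of bidegree $(3,1)$. We find that, for each $y$, the function $x\mapsto S(x)(y,y)$ is a polynomial of degree at most $2$ up to $O(r^{9/2})$. Taking $|y|=r$, we conclude that
\begin{equation}\label{eq:Sreg}
\inf_{\deg g\leq2}\ \sup_{|x|\leq r}|S(x)-g(x)|\leq Cr^{5/2},
\end{equation}
uniformly in $v$ and in small $r$.

We now show that $S$ is smooth. Fix $v$, and let $S^{(i)}$ be the slope in the chart of $\varphi_{-i}v$. Let $\Lambda_i$ be the linear map with $x_{\varphi_{-i}v}=\Lambda_ix_v$, so that $\|\Lambda_i\|\leq Ce^{-i}$ and $\|\Lambda_i^{-1}\|\leq Ce^{ai}$.

The transition between two consecutive charts is symplectic, preserves $\{q=0\}$, and is linear on it. Its differential along this axis is therefore block triangular, with constant diagonal blocks and a smooth off-diagonal block. So slopes transform by a constant congruence plus a smooth term. Iterating, on a fixed small ball we have
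\[
S^{(0)}(x)=\Lambda_m^{-1}S^{(m)}(\Lambda_mx)\Lambda_m^{-\top}+\sum_{i<m}\Lambda_i^{-1}Q_i(\Lambda_ix)\Lambda_i^{-\top},
\]
where the $Q_i$ are uniformly bounded in every $C^l$ norm. By \eqref{eq:Sreg}, the third finite differences of the first term are $O(e^{(2a-5/2)m})$, and so tend to $0$.

Let $\tilde Q_i$ be $Q_i$ minus its Taylor polynomial of degree $2$ at the origin, and set
\[
\tilde S(x)=\sum_{i\geq0}\Lambda_i^{-1}\tilde Q_i(\Lambda_ix)\Lambda_i^{-\top}.
\]
The $i$-th term is $O(e^{(2a-3)i})$ in every $C^l$ norm, so $\tilde S$ is smooth with uniform bounds. The third differences of $S^{(0)}-\tilde S$ vanish. Hence it is a polynomial of degree at most $2$, and it is uniformly bounded on the ball.

We have shown that the weak stable distribution is uniformly smooth along strong unstable leaves. It is also uniformly smooth along its own leaves. By Journ\'e's lemma \cite{Jou88} it is $C^\infty$. Intersecting with the contact hyperplane and applying the flip $v\mapsto-v$, we see that $E^s$ and $E^u$ are $C^\infty$.

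Benoist, Foulon and Labourie \cite{BFL92} proved that the geodesic flow of a closed negatively curved manifold with $C^\infty$ Anosov splitting is smoothly conjugate to that of a negatively curved locally symmetric manifold. Besson, Courtois and Gallot \cite{BCG95} proved that, for $n\geq3$, such a conjugacy forces the two manifolds to be isometric. So $M$ is locally symmetric. Since $a<2$, it has constant curvature.\qed

\section{Proof of Theorem \ref{thm:vis}}\label{sec:vis}

By Lemma \ref{lem:cross} we have $N_v=e^{\Psi_v}$, and we will deduce \eqref{eq:hyp}. Lemmas \ref{lem:taylor}(2) and \ref{lem:compare} give $\cH_1(\eta)=\cP_1(\eta)$ for all $\eta$.

The function $N_v$ equals $1$ when $x=0$ or $y=0$. By \eqref{eq:kernel}, so does $K^1_v$. Therefore
\[
K_v^1=1+B_v(x,y),
\]
where $B_v$ is a bilinear form on $V(v^-)\times V(v^+)$ that depends continuously on $v$. We write $B_{\xi,\eta}$ and $\Omega_{\xi,\eta}$ for $B_v$ and $\Omega_v$ when $(v^+,v^-)=(\xi,\eta)$. Our aim is to show that $B$ is a constant multiple of $\Omega$.

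For fixed $y$ and $x\to0$, we claim that
\begin{equation}\label{eq:diff}
\log N_v=B_v(x,y)+o(|x|),\qquad \Phi_v=\Omega_v(x,y)+o(|x|).
\end{equation}
The first formula follows from \eqref{eq:balls} and \eqref{eq:kernel}, since $2-\delta>a$. For the second, replace $v$ by $\varphi_tv$, where $e^{at}|x|=e^{-t}$. This changes neither $\Phi_v$ nor $\Omega_v(x,y)$. Both coordinates are now $O(|x|^{1/(1+a)})$, and Lemma \ref{lem:taylor} gives an error $O(|x|^{3/(1+a)})=o(|x|)$.

For $\eta\neq\eta_0$, consider the functions
\[
f_{\eta,\eta_0}(\xi)=\log\frac{\Theta(\xi,\eta)}{\Theta(\xi,\eta_0)},\qquad
g_{\eta,\eta_0}(\xi)=2(\xi|\eta)-2(\xi|\eta_0)
\]
on $\partial X\setminus\{\eta,\eta_0\}$. By \eqref{eq:diff} they are $C^1$, with
\begin{equation}\label{eq:df}
d_\xi f_{\eta,\eta_0}=B_{\xi,\eta_0}(\cdot,\eta-\eta_0),\qquad
d_\xi g_{\eta,\eta_0}=\Omega_{\xi,\eta_0}(\cdot,\eta-\eta_0).
\end{equation}
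Here $\eta-\eta_0\in V(\xi)$ is the difference in the affine space $\partial X\setminus\{\xi\}$, and $V(\eta_0)$ is identified with $T_\xi\partial X$.

We have $f_{\eta,\eta_0}=f_{\eta,\eta_1}+f_{\eta_1,\eta_0}$, and likewise for $g$. It follows that the two linear maps $V(\xi)\to T_\xi^*\partial X$ in \eqref{eq:df} do not depend on $\eta_0$. The second is invertible. So there is an endomorphism $A(\xi)$ of $V(\xi)$, depending on $\xi$ alone, with $B_{\xi,\eta}(x,y)=\Omega_{\xi,\eta}(x,A(\xi)y)$. Exchanging the roles of the two variables, we also get an endomorphism $A'(\eta)$ of $V(\eta)$, and
\begin{equation}\label{eq:adj}
B_{\xi,\eta}(x,y)=\Omega_{\xi,\eta}(x,A(\xi)y)=\Omega_{\xi,\eta}(A'(\eta)x,y)\qquad\text{for all }\xi\neq\eta .
\end{equation}
Thus $A(\xi)$ and $A'(\eta)$ are adjoint to each other, and all these endomorphisms are similar.

They have a real eigenvalue. Indeed, $g_{\eta,\eta_0}$ has no critical point, and it tends to $+\infty$ at $\eta$ and to $-\infty$ at $\eta_0$. So its level sets are compact $C^1$ hypersurfaces. Let $\xi$ maximize $f_{\eta,\eta_0}$ on one of them. There the two differentials in \eqref{eq:df} are proportional, so $\eta-\eta_0$ is an eigenvector of $A(\xi)$. Call the eigenvalue $c$.

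Suppose that $A(\xi)\neq c\,\mathrm{Id}$ for some $\xi$, and hence for all $\xi$. For every $\eta$, choose nonzero vectors
\[
\lambda_\eta\in\operatorname{ran}(A'(\eta)-c),\qquad\lambda'_\eta\in\ker(A(\eta)-c).
\]
They define nonzero linear forms on $\cH_1(\eta)=\cP_1(\eta)$ that vanish on constants. By \eqref{eq:adj},
\[
(\lambda_\eta\otimes\lambda'_\xi)K^1_{\xi,\eta}=B_{\xi,\eta}(\lambda_\eta,\lambda'_\xi)=c\,\Omega_{\xi,\eta}(\lambda_\eta,\lambda'_\xi)=0
\]
for all $\xi\neq\eta$. This contradicts Lemma \ref{lem:nondeg}.

Hence $B=c\,\Omega$, and the same lemma shows that $c\neq0$. By \eqref{eq:df}, the function $f_{\eta,\eta_0}-c\,g_{\eta,\eta_0}$ is constant on $\partial X\setminus\{\eta,\eta_0\}$, which is connected because $d\geq2$. Comparing its values at $\xi$ and $\xi_0$ gives $\log N_v=c\,\Phi_v$. This is \eqref{eq:hyp}, so $M$ has constant curvature by Section \ref{sec:PS}.\qed

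\end{document}
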